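\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.2in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{convention}{Convention}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}

\title{A product theorem for groups acting on CAT(0) spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Product set growth, approximate groups, CAT(0) groups, uniform growth, topological overlap}

\begin{document}

\begin{abstract}
We study product set growth and uniform growth in an arbitrary CAT(0) group. We prove that every finite subset $U$ with $|U^3|\le K|U|$ is covered by polynomially many (in $K$) cosets of an abelian subgroup. We also classify the finitely generated subgroups in which $|U^3|\ge\alpha|U|^{1+\beta}$ for all generating sets $U$: they are those with no infinite commensurated abelian subgroup.

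Moreover, in every non-virtually abelian subgroup and for every generating set, the ball of radius $n\ge n_0$ has at least $\exp(n^\gamma)$ elements, where $n_0$ and $\gamma>0$ depend only on the ambient group. For closed manifolds of non-positive curvature, all constants depend only on the dimension.
\end{abstract}
\maketitle

\section{Introduction}

Let $G$ be a group. For a finite subset $U\subset G$, write $U^n=\{u_1\cdots u_n:u_i\in U\}$. For a finite symmetric set $S$, write $S^{\le n}$ for the ball of radius $n$ in the group $\langle S\rangle$. A finitely generated group has \textit{uniform exponential growth} if there is $\omega>1$ with $|S^{\le n}|\ge\omega^n$ for all $n$ and all finite symmetric generating sets $S$. It has \textit{product set growth} if there are $\alpha,\beta>0$ with $|U^n|\ge(\alpha|U|)^{\beta n}$ for all $n$ and all finite generating sets $U$. The second property implies \textit{Helfgott type growth}, an inequality of the form $|U^3|\ge\alpha|U|^{1+\beta}$; see \cite{Hel,Ker}.

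These properties have been established mainly in two settings. The first is linear groups, where uniform exponential growth in characteristic zero is due to Eskin--Mozes--Oh \cite{EMO}, and polynomial bounds for sets of small tripling to Breuillard--Green--Tao \cite{BGT1} and Pyber--Szab\'o \cite{PS}. The second is groups with suitable actions on hyperbolic spaces. Product set growth holds in free groups \cite{Raz,Saf}, in hyperbolic groups \cite{DS}, and for many subgroups of mapping class groups and right-angled Artin groups \cite{Ker}. Wan and Yang \cite{WY} treated both properties for proper actions on products of hyperbolic spaces.

Much less is known for \textit{CAT(0) groups}, the groups acting properly and cocompactly on a proper CAT(0) space. Their finitely generated subgroups are virtually abelian or non-amenable \cite{AB}, but this gives no bound independent of the generating set. Uniform exponential growth has been obtained under additional cubical or hierarchical hypotheses \cite{KS,GJN,ANS}; see also \cite{BF}. For a general CAT(0) group, the only uniform results we have found in the literature are those valid in all groups. These are the structure theorem for approximate groups \cite{BGT2}, which gives no explicit bound on the number of cosets, and the growth bound $n^{c(\log\log n)^c}$ of Shalom--Tao \cite{ST}.

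In this paper we prove a product theorem with polynomial bounds for all CAT(0) groups. No assumption is made on rank or linearity, and no action on a hyperbolic space is used. To track the constants we work with the following class of actions. For a finite set $F$ of isometries of $X$, put $\lambda(F,X)=\inf_{x\in X}\max_{g\in F}|x-gx|$.

\begin{defn}\label{Tame}
Let $m,M\ge1$ be integers. A proper action of $G$ by semisimple isometries on a complete CAT(0) space $X$ is \textit{$(m,M)$-tame} if there is $r_0\ge0$ such that:
\begin{enumerate}
\item[(T1)] every compact subset of $X$ has a continuous map to $\R^m$ whose fibres have diameter at most $r_0$;
\item[(T2)] every finite $F\subset G$ with $\lambda(F,X)\le4r_0$ has at most $M$ elements.
\end{enumerate}
\end{defn}

Every CAT(0) group has a tame action. Moreover, a proper semisimple action of a torsion-free group on a complete CAT(0) space of dimension $D$ is $(2D+1,1)$-tame, whether or not it is cocompact. See Lemma \ref{Examples}.

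\subsection{Product set growth}
The main result is the following.

\begin{theorem}[Theorem \ref{Approx}]\label{Thm1}
Let $G$ have an $(m,M)$-tame action; for instance, let $G$ be a CAT(0) group. There is $C=C(m,M)$ such that for every $K\ge2$, every finite $U\subset G$ with $|U^3|\le K|U|$ is covered by at most $K^C$ left cosets of an abelian subgroup.
\end{theorem}

Some condition such as (T2) is needed. If $F$ is a non-abelian finite group, then $F\wr\Z$ acts properly on a product of two trees and contains the subgroups $F^n$, which violate the conclusion.

A subgroup $\Lambda\le H$ is \textit{commensurated} if $\Lambda\cap h\Lambda h^{-1}$ has finite index in $\Lambda$ and in $h\Lambda h^{-1}$ for every $h\in H$. Kerr \cite{Ker} asked for dichotomies describing the subgroups of a given group which have uniform product set growth. For Helfgott type growth we obtain a complete answer, and the sets $U$ need not be symmetric.

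\begin{theorem}\label{Thm2}
Let $G$ have an $(m,M)$-tame action. There are $\alpha,\beta,\gamma>0$ depending only on $m,M$ such that for every finitely generated $H\le G$ exactly one of the following is true.
\begin{enumerate}
\item $H$ has a commensurated subgroup isomorphic to $\Z^k$ with $k\ge1$. In this case $H$ has arbitrarily large finite generating sets $U$ for which $|U^3|/|U|$ is bounded.
\item Every finite $U$ with $\langle U\rangle=H$ satisfies
$$|U^3|\ge\alpha|U|^{1+\beta}\qquad\text{and}\qquad|U^n|\ge(\alpha|U|)^{\beta n^\gamma}\quad(n\ge1).$$
\end{enumerate}
\end{theorem}

In case (1) the commensurated subgroup need not be virtually central, by the examples of Leary--Minasyan \cite{LM}.

\subsection{Uniform growth}
For the growth of balls, the only exceptions are the virtually abelian subgroups.

\begin{theorem}\label{Thm3}
Let $G$ have an $(m,M)$-tame action. There are $\gamma>0$ and $n_0$ depending only on $m,M$ such that for every finite symmetric $S\subset G$, either $\langle S\rangle$ is virtually abelian or
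$$|S^{\le n}|\ge\exp(n^\gamma)\qquad\text{for all }n\ge n_0.$$
\end{theorem}

The action of the fundamental group of a closed non-positively curved $d$-manifold on its universal cover is $(d,1)$-tame. Hence:

\begin{corollary}\label{Mfd}
Theorems \ref{Thm1}, \ref{Thm2} and \ref{Thm3} hold for the fundamental group of every closed Riemannian $d$-manifold of non-positive sectional curvature, with constants depending only on $d$.
\end{corollary}

Under pinched negative curvature, Besson--Courtois--Gallot \cite{BCG} and Wan--Yang \cite[Theorem 1.5]{WY} proved bounds which are exponential in $n$, with constants depending also on the pinching. Corollary \ref{Mfd} has the weaker exponent $n^\gamma$, but it allows flats of any dimension and needs no lower curvature bound.

Our exponent $\gamma$ is small and not explicit, so Theorem \ref{Thm3} falls short of uniform exponential growth. The following question is not settled here. Its analogue for acylindrically hyperbolic groups was recently answered in the negative \cite{SS}.

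\begin{question}
Does every non-virtually abelian, finitely generated subgroup of a CAT(0) group have uniform exponential growth?
\end{question}

The geometric input is Gromov's topological overlap theorem \cite{Gro}. Given an approximate group, we count its elements which move a point by at most $r$. For a fixed point we have no control on this count as $r$ varies. We show that when the point is chosen optimally for each $r$, dividing $r$ by $4$ changes the count by at most a polynomial factor. This produces subsets of all intermediate sizes, and convexity of displacement allows us to make them almost normal. The elements of a small almost normal set have large centralizers, and the flat torus theorem then yields abelian subgroups.

\subsubsection*{\textbf{Structure of the paper.}} Section \ref{Pre} collects facts about approximate groups, barycentres and abelian subgroups. Section \ref{Short} contains the estimate for short elements, Theorem \ref{NoJump}. In Section \ref{Cent} we derive large centralizers from it, and then commensurated abelian subgroups in Theorem \ref{Comm}. Theorems \ref{Thm1} and \ref{Thm2} are proved in Section \ref{PSG}, and Theorem \ref{Thm3} in Section \ref{UG}.

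\section{Preliminary}\label{Pre}

We write $|x-y|$ for the distance in $X$, and $Z(\cdot)$ for centralizers in $G$.

\subsection{Approximate groups}
A \textit{$K$-approximate group} is a finite symmetric set $A$ containing $1$ such that $A^2$ is covered by $K$ left translates of $A$. Then $A^k$ is covered by $K^{k-1}$ left translates of $A$. We use the following standard facts; see \cite[Chapter 2]{Toi}.

\begin{lemma}\label{Basic}
Let $U,V$ be finite non-empty subsets and $H$ a subgroup of a group.
\begin{enumerate}
\item $U$ is covered by at most $|UV|/|V|$ left translates of $VV^{-1}$.
\item If $|U^3|\le K|U|$, then $|(U\cup U^{-1}\cup\{1\})^3|\le27K^3|U|$.
\item If $V$ is symmetric, contains $1$ and $|V^3|\le K|V|$, then $|V^k|\le K^{k-2}|V|$ for $k\ge3$, and $V^2$ is a $K^3$-approximate group.
\item If $A$ is a $K$-approximate group, then $A^k\cap H$ is covered by $K^{k-1}$ left translates of $A^2\cap H$. In particular, $A^2\cap H$ is a $K^3$-approximate group.
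\item If $T_1,\dots,T_j$ are $K$-approximate groups, then $\bigcap_iT_i^2$ is a $K^{3j}$-approximate group.
\item If $V\cap H\ne\varnothing$, then $U$ meets at most $|UV|/|V\cap H|$ left cosets of $H$.
\end{enumerate}
\end{lemma}

We also use repeatedly that if $a\mapsto a^{-1}ca$ takes at most $q$ values on a finite set $E$, then $|EE^{-1}\cap Z(c)|\ge|E|/q$.

\subsection{Tame actions and barycentric simplices}

\begin{lemma}\label{Examples}
\begin{enumerate}
\item A proper cocompact action on a proper CAT(0) space is $(m,M)$-tame for some $m,M$.
\item Let a torsion-free group act properly by semisimple isometries on a complete CAT(0) space $X$. If compact subsets of $X$ have covering dimension at most $D$, the action is $(2D+1,1)$-tame. If $X$ is a Hadamard $d$-manifold, it is $(d,1)$-tame.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The action is semisimple by \cite[II.6.10]{BH}. Cover $X$ by finitely many orbits of open balls of radius $1/2$. This cover has multiplicity at most $D+1$ for some $D$. A partition of unity maps each compact set to a finite complex of dimension at most $D$, with fibres of diameter at most $1$, and this complex embeds in $\R^{2D+1}$. So (T1) holds with $r_0=1$. By properness and cocompactness, the number of elements moving $x$ by at most $5$ is bounded independently of $x$. This gives (T2).

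(2) Take $r_0=0$. A compact metric space of dimension at most $D$ embeds in $\R^{2D+1}$, and a Hadamard $d$-manifold is homeomorphic to $\R^d$. Every $g\ne1$ has positive translation length, which gives (T2).
\end{proof}

\begin{convention}
From now on $G\curvearrowright X$ is $(m,M)$-tame, and $r_0$ is as in Definition \ref{Tame}. The letters $C,C'$ denote constants depending only on $m,M$, whose values may change from line to line.
\end{convention}

A finite subgroup of $G$ fixes a point, so it has order at most $M$.

Every finitely supported probability measure on $X$ has a barycentre. The barycentre map $b$ is equivariant, and it is $1$-Lipschitz for the Wasserstein distance $W_1$ \cite[Theorem 6.3]{Stu}. For $y_0,\dots,y_m\in X$, the \textit{barycentric simplex} $\Delta(y_0,\dots,y_m)$ is the set of points $b(\sum_ip_i\delta_{y_i})$, where $p$ ranges over probability vectors (compare \cite{Kle}). The Lipschitz property has two consequences.
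\begin{enumerate}
\item[(B1)] If the $y_i$ are pairwise within distance $R$, then for $t\ge1$ the simplex is covered by at most $Ct^m$ sets of diameter at most $R/t$.
\item[(B2)] If an isometry moves every $y_i$ by at most $r$, it moves every point of the simplex by at most $r$.
\end{enumerate}

\begin{theorem}[Gromov \cite{Gro}; see also \cite{Kar,DKW}]\label{Overlap}
For every $m$ there is $c_m>0$ with the following property. For every continuous map from a simplex with $N\ge m+1$ vertices to $\R^m$, some point of $\R^m$ lies in the images of at least $c_m\binom N{m+1}$ faces of dimension $m$.
\end{theorem}

\subsection{Abelian subgroups}
For an abelian group $\Lambda$ and $w\in\Lambda$, write $\bar w$ for the image of $w$ in $\Lambda\otimes\Q\subset\Lambda\otimes\R$.

\begin{lemma}\label{Flat}
Let $\Lambda\le G$ be finitely generated and abelian. Then $\Lambda$ has rank at most $m$, and there is a Euclidean norm on $\Lambda\otimes\R$ for which $\|\bar w\|$ is the translation length of $w$. Moreover, $w\mapsto\bar w$ extends to a homomorphism $\chi_\Lambda:Z(\Lambda)\to\Lambda\otimes\R$.
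\end{lemma}
\begin{proof}
Let $\Lambda_0\cong\Z^k$ have finite index in $\Lambda$. By the flat torus theorem \cite[II.7.1]{BH}, the minimal set of $\Lambda_0$ splits as $Y\times\R^k$. The group $\Lambda_0$ acts trivially on $Y$ and as a lattice of translations on $\R^k$, and $Z(\Lambda)$ preserves the splitting. An isometry of $\R^k$ commuting with a lattice is a translation. Identifying the translation group with $\Lambda_0\otimes\R=\Lambda\otimes\R$ gives the norm and $\chi_\Lambda$. The required formulas hold on $\Lambda_0$, hence on $\Lambda$ by taking powers. If $k>m$, the Borsuk--Ulam theorem applied to a large round $m$-sphere in $\R^k$ contradicts (T1).
\end{proof}

Put $L(\Lambda)=\ker\chi_\Lambda$. This is a normal subgroup of $Z(\Lambda)$ containing all commutators, and $L(\Lambda)\cap\Lambda$ is the torsion subgroup $\operatorname{tor}\Lambda$. Define the \textit{complexity}
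$$\kappa(\Lambda)=\operatorname{rank}\Lambda+\log_2|\operatorname{tor}\Lambda|.$$
It takes finitely many values, all at most $m+\log_2M$.

\begin{lemma}\label{Step}
Let $\Lambda\le G$ be finitely generated and abelian.
\begin{enumerate}
\item If $c\in L(\Lambda)\setminus\Lambda$, then $\kappa(\langle\Lambda,c\rangle)\ge\kappa(\Lambda)+1$. If $c$ has infinite order, the rank increases.
\item If $Y\subset Z(\Lambda)$ is finite and $[a,b]\in\Lambda$ for all $a,b\in Y$, then the centre of $\langle Y\rangle$ has index at most $C$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) If $c$ has finite order, the torsion subgroup at least doubles. Otherwise $\langle c\rangle\cap\Lambda$ is trivial, since it lies in $\operatorname{tor}\Lambda$.

(2) Let $\Gamma=\langle Y\rangle$. The commutators $[a,b]$ are central in $\Gamma$ and lie in $L(\Lambda)\cap\Lambda$, so $|[\Gamma,\Gamma]|\le M$. Hence every conjugacy class of $\Gamma$ has at most $M$ elements, and the centre has finite index. The torsion elements of $\Gamma$ form a finite subgroup, and the quotient by it is free abelian of rank at most $m$. Thus $\Gamma$ is generated by at most $m+\log_2M$ elements, and the centre has index at most $M^{m+\log_2M}$.
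\end{proof}

The representation in the next lemma is the one studied in \cite{HP,LM}.

\begin{lemma}\label{Modular}
Let $H\le G$, and let $\Lambda\le H$ be a commensurated, finitely generated abelian subgroup. Put $V=\Lambda\otimes\Q$, and let $\Lambda^H$ be the normal closure of $\Lambda$ in $H$.
\begin{enumerate}
\item There is a norm-preserving representation $\rho:H\to\mathrm{GL}(V)$ with $\rho(h)\bar w=\overline{hwh^{-1}}$ whenever $w,hwh^{-1}\in\Lambda$.
\item If $w\in\Lambda$ and $\rho(h)\bar w=\bar w$, then $h$ commutes with a positive power of $w$.
\item There is a homomorphism $\chi:\Lambda^H\to V$ with $\chi(hwh^{-1})=\rho(h)\bar w$ for all $h\in H$, $w\in\Lambda$. In particular, $\chi(hgh^{-1})=\rho(h)\chi(g)$ for $g\in\Lambda^H$.
\end{enumerate}
\end{lemma}
\begin{proof}
Conjugation by $h$ is an isomorphism between finite-index subgroups of $\Lambda$ which preserves translation length. This gives (1). For (2), choose $k\ge1$ with $hw^kh^{-1}\in\Lambda$. This element differs from $w^k$ by a torsion element of $\Lambda$, which disappears on taking a further power.

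For (3), consider finitely many conjugates $h_iw_ih_i^{-1}$. They all centralize $\Lambda_0=\Lambda\cap\bigcap_ih_i\Lambda h_i^{-1}$, and each has a positive power in $\Lambda_0$. Therefore $\chi_{\Lambda_0}(h_iw_ih_i^{-1})=\rho(h_i)\bar w_i$ in $\Lambda_0\otimes\R=\Lambda\otimes\R$. So the stated formula respects every relation among the conjugates.
\end{proof}

\section{Short elements in approximate groups}\label{Short}

We first show that a set with small doubling sends a suitable point close to a single barycentric simplex, for a large proportion of its elements.

\begin{lemma}\label{Capture}
Let $T\subset G$ be finite and non-empty, and let $x\in X$. There are $z\in X$, elements $g_0,\dots,g_m\in T^2$ and a subset $E\subset T$ with
$$|E|\ge\frac1C\left(\frac{|T|}{|T^2|}\right)^{m+1}|T|,$$
such that $ez$ is within distance $r_0$ of $\Delta(g_0x,\dots,g_mx)$ for every $e\in E$.
\end{lemma}
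\begin{proof}
Map the abstract simplex with vertex set $T$ to $X$ by $p\mapsto b(\sum_tp_t\delta_{tx})$, and compose with a map to $\R^m$ given by (T1) for the image. By Theorem \ref{Overlap}, there is $z\in X$ within $r_0$ of $\Delta(t_0x,\dots,t_mx)$ for at least $|T|^{m+1}/C$ tuples $(t_0,\dots,t_m)$ of elements of $T$. If $|T|\le m$, the same holds for any $z\in Tx$, using a constant tuple.

By equivariance, for each $e\in T$ the point $ez$ is within $r_0$ of $\Delta(g_0x,\dots,g_mx)$ for at least $|T|^{m+1}/C$ tuples of elements of $T^2$. There are $|T^2|^{m+1}$ such tuples in all, and averaging gives the result.
\end{proof}

Let $N\subset G$ be a $K$-approximate group, with $K\ge2$. Define
$$N(x,r)=\{g\in N^2:|x-gx|\le r\},\qquad\phi(r)=\max_{x\in X}|N(x,r)|.$$
If $g,g'$ lie in the same left translate of $N$, then $g^{-1}g'\in N^2$. It follows that
\begin{equation}\label{Powers}
|\{g\in N^k:|x-gx|\le r\}|\le K^{k-1}\phi(2r)\qquad\text{for all }x,r,k.
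\end{equation}
For large $r$ we have $\phi(r)=|N^2|$. Since $N^2$ has finitely many subsets, (T2) provides $r_1>4r_0$ with $\phi(r_1)\le M$. Fix such an $r_1$.

\begin{lemma}\label{Recentre}
If $t\ge1$ and $r\ge tr_1$, then
$$\frac{\phi(r)}{\phi(r/t)}\le Ct^mK^{3m+4}\left(\frac{\phi(4r)}{\phi(r)}\right)^{m+1}.$$
\end{lemma}
\begin{proof}
Choose $x$ so that $T=N(x,r)$ has $\phi(r)$ elements. By \eqref{Powers}, $|T^2|\le K^3\phi(4r)$. Apply Lemma \ref{Capture} to $T$ and $x$. The vertices $g_ix$ are pairwise within distance $4r$, so by (B1) their simplex is covered by $Ct^m$ sets of diameter at most $r/2t$. Also, $E\subset N^2$ is covered by $K$ left translates of $N$.

Since $2r_0\le r/2t$, there is $E'\subset E$ of size at least $|E|/(Ct^mK)$ which lies in one left translate of $N$ and for which $E'z$ has diameter at most $r/t$. For $e\in E'$ we have $e^{-1}E'\subset N(z,r/t)$. Thus $\phi(r/t)\ge|E|/(Ct^mK)$. Inserting the lower bound for $|E|$ proves the lemma.
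\end{proof}

The exponent $m+1$ in Lemma \ref{Recentre} does not depend on $t$. This prevents the losses from accumulating as the scale decreases.

\begin{theorem}\label{NoJump}
For every integer $i\ge0$, we have $\phi(4^{i+1}r_1)\le K^C\phi(4^ir_1)$.
\end{theorem}
\begin{proof}
Put $J_i=\log\phi(4^{i+1}r_1)-\log\phi(4^ir_1)\ge0$ and $s=m+2$. By Lemma \ref{Recentre}, there is $\Theta$ with $0\le\Theta\le C\log K$ such that
$$J_{i-s'}+\dots+J_{i-1}\le(m+1)J_i+\Theta\qquad\text{whenever }1\le s'\le\min\{s,i\}.$$
Call $i$ \textit{good} if $J_i\le\Theta$. Every large $i$ has $J_i=0$ and is good. If $i$ is good, the displayed sum is at most $s\Theta$. So if $i\ge s$, then each of $J_{i-s},\dots,J_{i-1}$ is at most $s\Theta$, and one of these $s$ indices is good. If $i<s$, then $J_j\le s\Theta$ for all $j<i$. Descending through good indices gives $J_j\le s\Theta$ for every $j$.
\end{proof}

\section{Large centralizers}\label{Cent}

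The aim of this section is Theorem \ref{Comm}. We measure sizes up to subpolynomial factors, in the spirit of Hrushovski's coarse dimension \cite{Hru}.

\begin{convention}
Every object in this section, including $G$ and $X$, depends on a suppressed index $\nu$. Only $m$ and $M$ are fixed. Assertions are made for all large $\nu$. We fix a sequence $P=P_\nu\to\infty$, and write $a\lesssim b$ if $a\le P^{o(1)}b$, and $a\approx b$ if also $b\lesssim a$. When an estimate is asserted for all elements of a set, the $o(1)$ does not depend on the element.

A quantity is \textit{negligible} if it is $\lesssim1$. If $K$ is negligible, so is $K^s$ for any sequence $s$ tending to infinity slowly enough. A \textit{coarse group} is a $K$-approximate group with $K\ge2$ negligible. We write $U\prec V$ if $U$ is covered by negligibly many left translates of $V$. This relation is transitive.
\end{convention}

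\subsection{Almost normal subsets}

\begin{defn}
A \textit{normal pair} $(A,N)$ consists of two coarse groups with $N\prec aNa^{-1}$ for all $a\in A$.
\end{defn}

For a normal pair, $N\prec aNa^{-1}$ also holds for all $a\in A^2$, by transitivity. The next lemma builds a normal pair from a set many of whose conjugates meet a fixed coarse group in a large subset.

\begin{lemma}\label{Normalize}
Let $A,T$ be coarse groups with $|T|\lesssim P$, and let $B$ be a finite non-empty set with
$$\sum_{a\in A}|B\cap aTa^{-1}|\gtrsim|A||B|.$$
Then there is a normal pair $(A',N')$ such that $A'\subset A^4$, $|A'|\approx|A|$, $|N'|\gtrsim|B|$, and $N'\subset aT^2a^{-1}$ for some $a\in A$.
\end{lemma}
\begin{proof}
Let $K$ be a common negligible constant for $A$ and $T$. For $c\in G$, let $p(c)$ be the proportion of $a\in A$ with $c\in aT^2a^{-1}$. Let $\bar p$ be the average of $p$ over $B$. By hypothesis, $1/\bar p$ is negligible. For a tuple $\mathbf a=(a_1,\dots,a_j)$ of independent uniform elements of $A$, put
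$$N_{\mathbf a}=\bigcap_{i=1}^ja_iT^2a_i^{-1},\qquad\mu_j=\mathbb E|N_{\mathbf a}|=\sum_{c\in G}p(c)^j.$$
Then $\mu_1=|T^2|\lesssim P$, and $\mu_j\ge|B|\bar p^{\,j}$ by Jensen's inequality. Let $s\to\infty$ so slowly that $(K/\bar p)^{2^s}$ is negligible. Then $\mu_1/\mu_{2^s}\lesssim P$, so some $j\in\{1,2,4,\dots,2^{s-1}\}$ satisfies $\mu_j/\mu_{2j}\le P^{(1+o(1))/s}$. Fix this $j$ and put $\theta=K^{-j}\mu_{2j}/\mu_j$. Then $1/\theta$ is negligible and $\mu_j\gtrsim|B|$.

Let $g$ be a uniform element of $A^2$, independent of $\mathbf a$. Let $q(c,g)$ be the proportion of $a\in A$ for which $c$ lies in both $aT^2a^{-1}$ and $(ga)T^2(ga)^{-1}$. Every pair of elements of $A$ has the form $(a,ga)$ with $g\in A^2$, so $\mathbb E_g\,q(c,g)\ge p(c)^2/K$. By Jensen's inequality,
$$\mathbb E_{\mathbf a}\mathbb E_g|N_{\mathbf a}\cap gN_{\mathbf a}g^{-1}|=\sum_c\mathbb E_g\,q(c,g)^j\ge K^{-j}\mu_{2j}=\theta\mu_j.$$
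Since $\mathbb E|N_{\mathbf a}|=\mu_j$, we can choose $N'=N_{\mathbf a}$ with
$$\mathbb E_g|N'\cap gN'g^{-1}|\ge\tfrac\theta2|N'|+\tfrac\theta2\mu_j.$$
In particular $|N'|\gtrsim|B|$. By Lemma \ref{Basic}(5), $N'$ is a coarse group.

Let $A_0$ be the set of $g\in A^2$ with $|N'\cap gN'g^{-1}|\ge\theta|N'|/4$. It is symmetric, contains $1$, and has at least $\theta|A^2|/4$ elements. Hence $|A_0^3|\lesssim|A_0|$, and $A'=A_0^2$ is a coarse group. For $g\in A_0$, the set $W=N'\cap gN'g^{-1}$ is symmetric and $|N'W|\lesssim|W|$. Lemma \ref{Basic}(1) gives
$$N'\prec W^2\subset gN'^2g^{-1}\prec gN'g^{-1}.$$
By transitivity, $(A',N')$ is a normal pair.
\end{proof}

We now use the geometry to shrink a normal pair. Put $\tau=1/(2m+2)$.

\begin{lemma}\label{Shrink}
Let $(A,N)$ be a normal pair with $P^\sigma\le|N|\lesssim P$ for a fixed $\sigma>0$. Suppose that $N$ lies in a subgroup $L$ normalized by $A$. Then there is a normal pair $(A',N')$ with $A'\subset A^4$, $|A'|\approx|A|$, $N'\subset L$ and
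$$|N|^{1/2}\lesssim|N'|\lesssim|N|^{1-\tau}.$$
\end{lemma}
\begin{proof}
Let $K$ be a common negligible constant for $A$ and $N$, and use the notation of Section \ref{Short} for $N$. Let $r$ be the least number of the form $4^ir_1$ with $\phi(r)\ge|N|^{1-\tau}$. Here $i\ge1$, because $\phi(r_1)\le M$. By Theorem \ref{NoJump},
\begin{equation}\label{Level}
|N|^{1-\tau}\le\phi(r)\qquad\text{and}\qquad\phi(kr)\le K^{Ck}|N|^{1-\tau}\quad\text{for all }k\ge1.
\end{equation}
Choose $x$ so that $T_0=N(x,r)$ has $\phi(r)$ elements. Apply Lemma \ref{Capture} to $A$ and $x$. We obtain $z\in X$, elements $a_0,\dots,a_m\in A^2$, and $E\subset A$ with $|E|\approx|A|$, such that $Ez$ lies in the $r_0$-neighbourhood of $\Delta(a_0x,\dots,a_mx)$.

\textbf{Step 1. Many elements are short at all points of $Ez$.} By Lemma \ref{Basic}(1), $N$ is covered by at most $|N^3|/|T_0|\lesssim|N|^\tau$ left translates of $T_0^2$. As $N\prec a_iNa_i^{-1}$, the set $N$ is also covered by $\lesssim|N|^\tau$ left translates of $a_iT_0^2a_i^{-1}$. Hence there is $B_0\subset N$ with
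$$|B_0|\gtrsim|N|^{1-(m+1)\tau}=|N|^{1/2}$$
which, for each $i$, lies in a single such translate. Every element of $B_0^{-1}B_0$ belongs to $a_iT_0^4a_i^{-1}$, so it moves $a_ix$ by at most $4r$. By (B2), it moves each point of $Ez$ by at most $4r+2r_0\le5r$.

\textbf{Step 2. Their conjugates lie in a smaller set.} For $e\in E$ we have $B_0\prec eNe^{-1}$. By the Cauchy--Schwarz inequality, there are $\gtrsim|B_0|^2$ pairs $g,g'\in B_0$ with $g^{-1}g'\in eN^2e^{-1}$. Summing over $e$ and choosing the best $g$, we find $B=g^{-1}B_0$ with
$$\sum_{e\in E}|B\cap eN^2e^{-1}|\gtrsim|A||B|.$$
Put $T_1=N(z,5r)$. By Step 1, $B\cap eN^2e^{-1}\subset eT_1e^{-1}$ for every $e\in E$.

\textbf{Step 3. Enlarging $T_1$ to a coarse group.} By \eqref{Powers} and \eqref{Level},
$$|T_1^k|\le K^{2k-1}\phi(10kr)\le K^{C'k}|N|^{1-\tau}\qquad(k\ge1).$$
Let $s\to\infty$ so slowly that $K^{3^s}$ is negligible. Then $|T_1^{3^s}|\lesssim|N|^{1-\tau}\lesssim P$. So for some $i<s$, the set $W=T_1^{3^i}$ satisfies $|W^3|\le P^{(1+o(1))/s}|W|$. By Lemma \ref{Basic}(3), $T=W^2$ is a coarse group. It satisfies $T_1\subset T\subset L$ and $|T|\lesssim|N|^{1-\tau}$.

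By Step 2, Lemma \ref{Normalize} applies to $A$, $T$ and $B$, and it gives the required pair.
\end{proof}

\begin{proposition}\label{Centralizer}
Let $A$ be a coarse group with $|A|\approx P$, and let $L$ be a subgroup normalized by $A$. Suppose that $|A^2\cap L|\ge P^\sigma$ for a fixed $\sigma>0$. Then more than $M$ elements $c\in L$ satisfy $|A^2\cap Z(c)|\gtrsim P$.
\end{proposition}
\begin{proof}
Put $N=A^2\cap L$. For $a\in A$ we have $a^{-1}Na\subset A^4\cap L\prec N$ by Lemma \ref{Basic}(4), so $(A,N)$ is a normal pair. Fix $\eta>0$, and choose $k$ with $(1-\tau)^k<\eta$. Applying Lemma \ref{Shrink} $k$ times gives a normal pair $(A',N')$ with
$$A'\subset A^{4^k},\qquad|A'|\approx P,\qquad N'\subset L,\qquad P^{\sigma/2^k}\lesssim|N'|\le P^\eta.$$

For $a\in A'$, some left translate of $aN'a^{-1}$ contains $\gtrsim|N'|$ elements of $N'$. Therefore $|N'^2\cap aN'^2a^{-1}|\gtrsim|N'|$. Sum over $a$ and use $|N'^2|\approx|N'|$. We see that there are $\gtrsim|N'|$ elements $c\in N'^2$, and so more than $M$, for each of which $a^{-1}ca\in N'^2$ holds for $\gtrsim P$ elements $a\in A'$. Such a $c$ satisfies $|A'^2\cap Z(c)|\gtrsim P/|N'|$. By Lemma \ref{Basic}(4), $|A^2\cap Z(c)|\ge P^{1-2\eta}$.

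This holds for each fixed $\eta$ and all large $\nu$. Letting $\eta$ tend to $0$ slowly with $\nu$ finishes the proof.
\end{proof}

\subsection{Commensurated abelian subgroups}

\begin{proposition}\label{LargeAbelian}
Let $A$ be a coarse group with $|A|\approx P$. Along a subsequence, there is a finitely generated abelian subgroup $\Lambda$ with $|A^2\cap\Lambda|\gtrsim P$.
\end{proposition}
\begin{proof}
Consider sequences of finitely generated abelian subgroups $\Lambda$, defined along some subsequence, which have constant complexity and satisfy $|A^2\cap Z(\Lambda)|\gtrsim P$. The trivial subgroup is an example. Choose such a sequence with the largest complexity, and put $A'=A^2\cap Z(\Lambda)$ and $L=L(\Lambda)$. Then $A'$ is a coarse group which normalizes $L$. By maximality and Lemmas \ref{Step}(1) and \ref{Basic}(4):
\begin{enumerate}
\item[$(*)$] along no further subsequence is there $c\in L\setminus\Lambda$ with $|A'^2\cap Z(c)|\gtrsim P$.
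\end{enumerate}
Since $|L\cap\Lambda|\le M$, Proposition \ref{Centralizer} and $(*)$ imply that $|A'^2\cap L|$ is negligible. So is $|A'^6\cap L|$. If $c$ is a commutator of two elements of $A'$, then its conjugates under $A'$ lie in $A'^6\cap L$, whence $|A'^2\cap Z(c)|\gtrsim P$. By $(*)$, all these commutators lie in $\Lambda$.

By Lemma \ref{Step}(2), the centre $\Lambda'$ of $\langle A'\rangle$ has bounded index, and in particular is finitely generated. Thus $|A'^2\cap\Lambda'|\gtrsim P$, and Lemma \ref{Basic}(4) gives $|A^2\cap\Lambda'|\gtrsim P$.
\end{proof}

The following statement concerns a single action again. It is the only result of this section used later.

\begin{theorem}\label{Comm}
There are $\delta\in(0,1]$ and an integer $P_0\ge2$, depending only on $m,M$, with the following property. Let $N\subset N^+$ be finite symmetric subsets of $G$ containing $1$, with
$$|N|\ge P_0\qquad\text{and}\qquad|(N^+)^3|\le|N|^{1+\delta}.$$
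Then some subset of $N^2$ generates an infinite abelian subgroup which is commensurated by every $g\in G$ with $gNg^{-1}\subset N^+$.
\end{theorem}
\begin{proof}
Otherwise there is a sequence of counterexamples with $P=|N|\to\infty$ and $|(N^+)^3|\lesssim P$. Call a sequence of subgroups $\Lambda$ \textit{large} if $N^+$ meets negligibly many left cosets of $\Lambda$. An intersection of two large subgroups is large. If $\Lambda$ is large, then $|N^2\cap\Lambda|\gtrsim P$. Conversely, if $|(N^+)^k\cap\Lambda|\gtrsim P$ for a fixed $k$, then $\Lambda$ is large, by Lemma \ref{Basic}(3) and (6).

Proposition \ref{LargeAbelian}, applied to the coarse group $N^2$, gives a large finitely generated abelian subgroup along a subsequence. Among all such sequences with constant rank, choose $\Lambda$ of least rank. The subgroup generated by $N^2\cap\Lambda$ is still large, so we may assume that it equals $\Lambda$. It has more than $M$ elements, hence is infinite.

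As we have a counterexample, some $g$ with $gNg^{-1}\subset N^+$ does not commensurate $\Lambda$. Then $\Lambda\cap g\Lambda g^{-1}$ has smaller rank than $\Lambda$. But $g\Lambda g^{-1}$ contains $g(N^2\cap\Lambda)g^{-1}\subset(N^+)^2$, so it is large. Hence $\Lambda\cap g\Lambda g^{-1}$ is large, contradicting the choice of $\Lambda$.
\end{proof}

\section{Product set growth}\label{PSG}

\subsection{Polynomial bounds}
We pass to centralizers repeatedly, now with polynomial losses. The device of counting the conjugates of a shortest element follows Breuillard--Green \cite{BG}.

\begin{theorem}\label{Approx}
Let $K\ge2$. Every $K$-approximate group $A\subset G$ is covered by at most $K^C$ left cosets of an abelian subgroup. The same holds for every finite $U\subset G$ with $|U^3|\le K|U|$.
\end{theorem}
\begin{proof}
The second statement follows from the first: by Lemma \ref{Basic}(2) and (3), $(U\cup U^{-1}\cup\{1\})^2$ is a $K^C$-approximate group containing $U$.

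Let $\Lambda$ be a finitely generated abelian subgroup. Put $A'=A^2\cap Z(\Lambda)$, $L=L(\Lambda)$ and $Q=K^3$, so that $A'$ is a $Q$-approximate group. We claim that one of the following holds:
\begin{enumerate}
\item[(i)] all commutators of elements of $A'$ lie in $\Lambda$;
\item[(ii)] some $c\in L\setminus\Lambda$ satisfies $|A'^2\cap Z(c)|\ge K^{-C}|A'|$.
\end{enumerate}
Assume that (i) fails. Put $N=A'^2\cap L$ and $N^+=A'^4\cap L$. By Lemma \ref{Basic}(4), $|(N^+)^3|\le Q^{11}|N|$.

\textbf{Case I}: $|N|<\max\{P_0,Q^{11/\delta}\}$. Let $c\notin\Lambda$ be a commutator of two elements of $A'$. Its conjugates under $A'$ lie in $A'^6\cap L$, which has at most $Q^5|N|\le K^C$ elements. So (ii) holds.

\textbf{Case II}: $|N|\ge\max\{P_0,Q^{11/\delta}\}$. By Theorem \ref{Comm}, a subset of $N^2\subset A'^4$ generates an infinite abelian subgroup $\Lambda'\le L$ commensurated by $H=\langle A'\rangle$. Let $\rho$ and $\chi$ be given by Lemma \ref{Modular} for $\Lambda'\le H$, and let $\Gamma$ be the normal closure of $\Lambda'$ in $H$. Let $v$ be a shortest non-zero vector in $\chi(A'^4\cap\Gamma)$.

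The set $\rho(A')v$ lies in $\chi(A'^6\cap\Gamma)$ and on the sphere of radius $\|v\|$. Cover $A'^6$ by $Q^5$ left translates of $A'$. Two elements of $\Gamma$ in the same translate differ by an element of $A'^2\cap\Gamma$, so their images under $\chi$ are equal or at distance at least $\|v\|$. A volume comparison in dimension at most $m$ gives $|\rho(A')v|\le3^mQ^5$. Hence at least $|A'|/(3^mQ^5)$ elements of $A'^2$ fix $v$.

Choose $w\in\Lambda'$ with $\bar w$ a non-zero multiple of $v$. By Lemma \ref{Modular}(2), these finitely many elements all commute with some positive power $c$ of $w$. The element $c\in L$ has infinite order, so $c\notin\Lambda$. Thus (ii) holds, and the claim is proved.

Start with $\Lambda=\{1\}$, and replace $\Lambda$ by $\langle\Lambda,c\rangle$ whenever (ii) holds. By Lemma \ref{Basic}(4), each replacement divides $|A^2\cap Z(\Lambda)|$ by at most $K^C$. By Lemma \ref{Step}(1), there are at most $m+\log_2M$ replacements. So we reach (i) with $|A'|\ge K^{-C}|A|$. By Lemma \ref{Step}(2), the centre of $\langle A'\rangle$ contains at least $|A'|/C$ elements of $A'^2\subset A^4$. Lemma \ref{Basic}(6) shows that $A$ meets at most $K^C$ left cosets of this abelian subgroup.
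\end{proof}

\subsection{Proof of Theorem \ref{Thm2}}
Suppose first that $H$ has no commensurated subgroup $\Z^k$ with $k\ge1$. Then it has no infinite, finitely generated, commensurated abelian subgroup. Let $\langle U\rangle=H$ and $|U^3|=K|U|$. Put $N=U\cup U^{-1}\cup\{1\}$ and $N^+=N^3$. By Lemma \ref{Basic}(2) and (3), $|(N^+)^3|\le(27K^3)^7|N|$. The conclusion of Theorem \ref{Comm} fails, so $|N|<P_0$ or $(27K^3)^7>|N|^\delta$. In either case,
\begin{equation}\label{Triple}
|U^3|\ge\alpha_0|U|^{1+\beta_0},
\end{equation}
where $\beta_0=\delta/21$ and $\alpha_0>0$ depends only on $m,M$.

For $k\ge3$, the set $W=U^k\cup U^{k+1}$ also generates $H$. Since $|U^j|$ is non-decreasing in $j$, we have $|W^3|\le4|U^{4k}|$. Apply \eqref{Triple} to $W$. It follows that there is $P_1=P_1(m,M)$ such that $|U|\ge P_1$ implies
$$|U^{4k}|\ge|U^k|^{1+\beta_0/2}\qquad(k\ge3).$$
Put $\gamma=\log_4(1+\beta_0/2)$. Iterating from $k=3$ gives $|U^n|\ge|U|^{(n/12)^\gamma}$ for all $n\ge1$, provided $|U|\ge P_1$. So (2) holds with $\alpha=\min\{\alpha_0,1/P_1\}$ and $\beta=\min\{\beta_0,12^{-\gamma}\}$; the second inequality in (2) is trivial when $|U|<P_1$.

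Now suppose that $\Lambda\cong\Z^k$, $k\ge1$, is commensurated in $H$. Let $S$ be a finite symmetric generating set containing $1$. Put $\Lambda_0=\bigcap_{g\in S^2}g\Lambda g^{-1}$, a finite-index subgroup of $\Lambda$, and
$$U=S\cup\{w\in\Lambda_0:\|\bar w\|\le R\}.$$
Conjugation preserves translation length. Moving the letters of $S$ to the left therefore gives
$$U^3\subset S^3\cdot\{w\in\Lambda:\|\bar w\|\le3R\}.$$
As $R\to\infty$, both $|U|$ and $|U^3|$ are comparable to $R^k$. This proves the assertion in (1), and shows that (2) fails. \qed

\section{Uniform growth}\label{UG}

To prove Theorem \ref{Thm3} we must handle subgroups which do have commensurated abelian subgroups. We apply Theorem \ref{Comm} inside the commutator subgroup. The first lemma is an adaptation of \cite[Lemma 4.4]{WY}.

\begin{lemma}\label{Commutators}
Let $H\le G$ be generated by a finite symmetric set $T$ containing $1$. If $H$ is not virtually abelian, then $|T^{2j+4}\cap[H,H]|\ge j+1$ for all $j\ge0$.
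\end{lemma}
\begin{proof}
The sets $\mathcal C_j=\{g[s,t]g^{-1}:s,t\in T,\ g\in T^j\}$ increase with $j$ and lie in $T^{2j+4}\cap[H,H]$. It suffices to show that they increase strictly. If $\mathcal C_j=\mathcal C_{j+1}$, then $\mathcal C_j$ is invariant under conjugation by $H$, so it generates $[H,H]$. Its centralizer $H'$ in $H$ has finite index, and $[H',H']$ is central in $H'$. Apply Lemma \ref{Step}(2) to a finite generating set of $H'$ and the subgroup generated by its commutators. It shows that $H'$ is virtually abelian, a contradiction.
\end{proof}

The second lemma uses a subset-sum argument going back to Milnor \cite{Mil}.

\begin{lemma}\label{Linear}
Let $H\le G$ be generated by a finite symmetric set $T$ containing $1$. Let $\Lambda$ be a commensurated abelian subgroup of $H$ generated by a subset $\Sigma\subset T^\ell$, and let $\rho$ be as in Lemma \ref{Modular}. Then either $|\rho(H)|\le3^{m^2}$, or $|T^{t(2t+\ell)}|\ge2^t$ for all $t\ge1$.
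\end{lemma}
\begin{proof}
Let $V_j$ be the subgroup of $\Lambda\otimes\Q$ generated by the vectors $\rho(g)\bar w$ with $g\in T^j$ and $w\in\Sigma$. These are lattices, and they increase with $j$. If $V_j=V_{j+1}$ for some $j$, then $\rho(H)$ preserves a lattice and a Euclidean norm, so it is finite. A finite subgroup of $\mathrm{GL}_k(\Z)$ injects into $\mathrm{GL}_k(\Z/3)$, and hence $|\rho(H)|\le3^{m^2}$.

Otherwise, for each $j\ge1$ there is a conjugate $c_j=g_jw_jg_j^{-1}\in T^{2j+\ell}$ with $\chi(c_j)\in V_j\setminus V_{j-1}$. The $2^t$ products $c_1^{\epsilon_1}\cdots c_t^{\epsilon_t}$ with $\epsilon_j\in\{0,1\}$ have distinct images under $\chi$, as one sees from the largest index at which two exponent vectors differ. They all lie in $T^{t(2t+\ell)}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm3}]
Let $\delta,P_0$ be given by Theorem \ref{Comm}. Put
$$\gamma=\tfrac14\log_4(1+\delta)\le\tfrac18,\qquad q=3^{m^2(m+1)},\qquad k_0=2P_0+4.$$
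Let $n$ be sufficiently large in terms of $m,M$. Suppose that $H=\langle S\rangle$ is not virtually abelian and that $|S^{\le n}|<\exp(n^\gamma)$.

For $i=0,\dots,m+1$ we construct a subgroup $H_i\le H$ of index at most $3^{m^2i}$, together with a finitely generated central subgroup $\Lambda_i\le H_i$ of rank at least $i$. For $i=m+1$ this contradicts Lemma \ref{Flat}. Start with $H_0=H$ and $\Lambda_0=\{1\}$.

Suppose that $H_i$ and $\Lambda_i$ have been constructed, with $i\le m$. The set $T=H_i\cap S^{\le2q}$ generates $H_i$ by \cite[Proposition 3.3]{SW}. Put $L=[H_i,H_i]$ and $f(k)=\log|T^k\cap L|$. By Lemma \ref{Commutators}, $f(k_0)\ge\log P_0\ge\log2$.

We claim that some $k$ with $k_0\le k\le n^{1/3}$ satisfies $f(4k)\le(1+\delta)f(k)$. If not, let $j$ be least with $4^jk_0>n^{1/3}$. Then
$$f(4^jk_0)\ge(1+\delta)^j\log2\ge(n^{1/3}/k_0)^{4\gamma}\log2>n^\gamma.$$
On the other hand, $T^{4^jk_0}\subset S^{\le8qn^{1/3}}\subset S^{\le n}$. This contradiction proves the claim.

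For this $k$, put $N=T^k\cap L$ and $N^+=T^{k+2}\cap L$. As $k\ge6$, we have $(N^+)^3\subset T^{4k}\cap L$. So Theorem \ref{Comm} gives an infinite abelian subgroup $\Lambda\le L$, generated by a subset of $T^{2k}$ and commensurated by $H_i$. Apply Lemma \ref{Linear} with $\ell=2k$ and $t=\lfloor n^{1/3}\rfloor$. We have $T^{t(2t+\ell)}\subset S^{\le8qn^{2/3}}\subset S^{\le n}$ and $2^t>\exp(n^\gamma)$. Therefore the first alternative holds: $|\rho(H_i)|\le3^{m^2}$.

Let $H_{i+1}=\ker\rho$. This finitely generated group contains $\Lambda$ and $\Lambda_i$. By Lemma \ref{Modular}(2), it centralizes a finite-index subgroup $\Lambda'$ of $\Lambda$. Thus $\Lambda_{i+1}=\Lambda_i\Lambda'$ is central in $H_{i+1}$. Finally, $\Lambda'\le[H_i,H_i]\le L(\Lambda_i)$ contains an element of infinite order. By Lemma \ref{Step}(1), $\Lambda_{i+1}$ has larger rank than $\Lambda_i$. This completes the construction and the proof.
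\end{proof}

\end{document}
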